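# Lipschitz Extension in $\ell_1^n$ Requires a Loss Polynomially Larger than $\sqrt n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the loss incurred when a Lipschitz function with values in a Banach space is extended from a subset of a finite-dimensional normed space. For $\ell_1^n$ the worst-case loss is known to lie between constant multiples of $\sqrt n$ and $n$. The lower bound comes from linear projections, which cannot give more. We prove that it is not sharp: up to logarithmic factors, the loss is at least $n^{13/24}$ for $\ell_1^n$, and at least $n^{6/11}$ for another $n$-dimensional normed space. The examples are finite, and they answer a question of Naor and Rabani on extension from finite subsets of $\ell_p$ for every $p\in[1,2]$.

## 1 Introduction

The Lipschitz extension modulus $e(X)$ of a normed space $X$ is the infimum of the numbers $K$ with the following property. For every $\Omega\subseteq X$, every Banach space $Z$ and every Lipschitz $f:\Omega\to Z$, there is an $F:X\to Z$ with
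$$F|_\Omega=f,\qquad \operatorname{Lip}(F)\le K\operatorname{Lip}(f).$$
If $\dim X=n$, a linear map on a subspace of $X$ always extends with loss at most $\sqrt n$. We show that nonlinear maps on subsets of $\ell_1^n$ can be polynomially harder to extend:
$$e(\ell_1^n)\ge n^{13/24}/(\log n)^{O(1)}.$$
The exact order of $e(\ell_1^n)$ is not determined here.

Section 2 collects notation and standard results. Section 3 constructs a graph with $\exp(\tilde O(h^{3/2}))$ vertices. It carries flows which point away from a given vertex, and which change very little when that vertex is moved. Section 4 discusses earlier work. Section 5 places a power of the graph in a Euclidean subspace of a quotient of $\ell_1^M$, and uses the flows to bound derivatives from below. Section 6 states the lower bounds for extension, and Section 7 concludes. The proofs are in Appendices A–C.

## 2 Preliminaries

Throughout, $h$ is a large power of $16$ and $L:=\log_2h$. The notation $\tilde O,\tilde\Omega$ hides fixed powers of $L$, and $c,C>0$ are absolute constants. "With high probability" means with probability tending to one as $h\to\infty$. We write $[r]:=\{1,\dots,r\}$.

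Let $\mathbb T:=\mathbb R/\mathbb Z$. For $y$ in $\mathbb R^m$, $\mathbb R^{2m}$ or $\mathbb T^m$, put $|y|:=(m^{-1}\sum_iy_i^2)^{1/2}$, taking $y_i\in[-\frac12,\frac12]$ on the torus. For $y\in\mathbb T^m$ define
$$\phi(y):=(\cos2\pi y_i,\sin2\pi y_i)_{i\in[m]},\qquad W(y):=\frac1m\sum_i\cos2\pi y_i .$$
Then $4|y-y'|\le|\phi(y)-\phi(y')|\le2\pi|y-y'|$. The function $W$ is $2\pi$-Lipschitz for $|\cdot|$, and $W(y)\ge1-2\pi^2|y|^2$.

Suppose that $Y_1,\dots,Y_m$ are independent and sub-Gaussian with parameters $\sigma_i$, meaning $\mathbb E\exp(Y_i^2/\sigma_i^2)\le2$. Hoeffding's inequality (Vershynin, 2018, Section 2.6) gives
$$\mathbb P\Big[\sum_i(Y_i-\mathbb EY_i)\ge t\Big]\le2\exp\Big(-ct^2\big/\sum_i\sigma_i^2\Big).\tag{1}$$
If all $\sigma_i\le\sigma$, then Markov's inequality gives, also for $\mathbb R^2$-valued $Y_i$,
$$\mathbb P[\,|Y|>t\sigma\,]\le2^me^{-mt^2}.\tag{2}$$

We use the low $M^*$ estimate (Pajor and Tomczak-Jaegermann, 1986; Vershynin, 2018, Section 9.4). If $N$ is even, $\mathcal K\subset\mathbb R^N$ is bounded, $H$ is a uniformly random subspace of dimension $N/2$ and $\gamma$ is a standard Gaussian vector, then
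$$\mathbb E\operatorname{diam}(\mathcal K\cap H)\le CN^{-1/2}\,\mathbb E\sup_{y\in\mathcal K}\langle\gamma,y\rangle.\tag{3}$$

We also use randomized smoothing over a cube (Gupal, 1977; Metel, 2022, Propositions 3 and 6), applied coordinatewise. Let $F$ be a Lipschitz map from $\mathbb R^r$ to a finite-dimensional space, and let $u$ be uniform on $[-\alpha/2,\alpha/2]^r$. Then $x\mapsto\mathbb EF(x+u)$ is $C^1$. Its $i$th partial derivative is $\alpha^{-1}$ times the difference of the averages of $F(x+\cdot)$ over the faces $u_i=\pm\alpha/2$.

## 3 A graph with slowly varying flows

### 3.1 Construction

Set
$$J=10L,\quad g=h^{3/2}L^6,\quad m=gL^4,\quad \epsilon=h^{-1/2}L^{-4},\quad \kappa=\epsilon/\sqrt m,\quad \beta=L^2\sqrt{h/g},$$
$$\eta=1/100,\quad\theta=h^{-10},\quad T=20L/\eta^2,\quad p_0=(\eta/10)^T,\quad\Delta=h^{30}/p_0=h^{O(1)}.$$

Let $S_1,\dots,S_J$ be disjoint alphabets of size $\Delta$. A letter of $S_j$, or its inverse, has *level* $j$. Let $Q$ be a group generated by all these letters, with no relation of length at most $20g$, and with $\log|Q|=O(gL)$.

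Such a group is given by the method of Margulis (1982). With $U=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$, the matrices $U^iU^{\mathsf T}U^{-i}$, $i\in[J\Delta]$, generate a free group. Words of length at most $20g$ have entries of size $e^{O(gL)}$, so one reduces modulo a larger integer.

Let $Q_j$ be the Cayley graph of the subgroup generated by the letters of level at least $j$. For a positive letter $s$, the edge $(q,sq)$ has *tail* $q$.

Let $\mathbb T_0$ be the finite subgroup of $\mathbb T$ generated by $\kappa h^{-10}$. It contains $g^{-1/2}$. Let $\tilde\phi$ be $\phi$ with each coordinate rounded to $h^{-10}\mathbb Z$. A *state* consists of
$$q_j\in Q_j,\quad b_j\in\mathbb T_0^m\quad(j\in[J]),\qquad c_j^l\in\mathbb T_0^m\quad(2\le j\le J,\ l\in[L]).$$
We write $c_j^0:=b_{j-1}$ and call $l$ the *stage*. The set $V$ of states satisfies $\log|V|=O(mL^3)$.

For each $j$ and each edge $a$ of $Q_j$, choose $\zeta_a\in\{\pm1\}^m$ and $M_a^1,\dots,M_a^L\in\{\pm1\}^{m\times2m}$, all uniformly and independently. A letter $s\in S_i$ acts on $V$ as follows. For every $j\le i$, with $a=(q_j,sq_j)$,
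$$q_j\mapsto sq_j,\qquad b_j\mapsto b_j+\zeta_a/\sqrt g,\qquad c_j^l\mapsto c_j^l+\kappa M_a^l\tilde\phi(c_j^{l-1}).\tag{4}$$
The right-hand sides use the old values, and all other coordinates are unchanged. This map is triangular, hence bijective. Thus the free group on the letters acts on $V$.

For $j\ge2$, give each edge $a$ of $Q_j$ labelled by $S_j$ an independent *gate*. It consists of $T$ independent uniform indices $i_t\in[m]$ and $T$ independent, uniformly placed arcs $I_t\subset\mathbb T$ of length $\eta/10$. For $s\in S_j$, the pair $\{x,sx\}$ is *open* if $c_j^L(x)_{i_t}\in I_t$ for every $t$, where the gate is that of $(q_j(x),sq_j(x))$. All pairs of level 1 are open.

The graph $\Gamma$ has vertex set $V$ and the open pairs as edges. Let $E_j(x)$ be the set of oriented edges of level $j$ leaving $x$, and let $\bar e$ be the reverse of $e$. Put $D_1=2\Delta$ and $D_j=2p_0\Delta$ for $j\ge2$.

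Let $\pi_j$ retain the coordinates $(q_i,b_i)_{i\ge j}$ and $(c_i^l)_{i>j}$, and put $\pi_0=\pi_1=\mathrm{id}$. The action descends to $\pi_j(V)$, where letters of level below $j$ act trivially. Let $d_j(z,z')$ be the distance between $\pi_{j-1}z$ and $\pi_{j-1}z'$ in the image graph $\pi_{j-1}(\Gamma)$.

Fix $j\ge2$. A *short word* is a reduced word of length at most $30h$ in letters of level at least $j-1$. It is *closed* if it fixes $q_j$. Closed words have a smaller effect on each successive stage.

**Proposition 1.** *With high probability the following hold for all $j\ge2$, $l\in[L]$ and $z\in V$.*

1. *A short word changes $b_{j-1}$ by at most $\beta$, and a single letter changes $c_j^l$ by at most $L^2\epsilon$, in the norm $|\cdot|$.*
2. *For a closed short word $w$ of length $r$,*
$$c_j^l(wz)-c_j^l(z)=\kappa\sum_aM_a^lv_a\pmod 1,$$
*where $a$ ranges over the edges of $Q_j$ crossed by $w$. The vectors $v_a$ depend only on $w$, $z$, the $\zeta$'s and the matrices of stages below $l$, and $|v_a|\le\beta$. The right-hand side has norm at most $2^{-l}r/\sqrt{hg}$, also after any one term is omitted.*

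### 3.2 Orienting the edges

Fix a level $j$, and let $\varrho=\varrho_j(x,z)$ be the distance between $q_j(x)$ and $q_j(z)$ in $Q_j$. If $\varrho\le20h$, let $\hat z$ be the image of $z$ under the geodesic word of $Q_j$ taking $q_j(z)$ to $q_j(x)$. For $j\ge2$, put $y^l:=c_j^l(\hat z)-c_j^l(x)$.

A *rule* of level $j$ consists of a condition on $(x,z)$ and a potential $\Phi(x,z)$. The rules are given in Table 1. An edge $(x,x')$ of level $j$ *points away from $z$* for a rule if $\Phi(x',z)$ and $\Phi(x,z)$ are both defined and $\Phi(x',z)<\Phi(x,z)$.

**Table 1: The rules of level $j$.** In Rule 2, $w$ ranges over reduced words of length at most $4g$ in letters of level at least $j$.

| Rule | Applies to $(x,z)$ when | $\Phi(x,z)$ |
|---|---|---|
| 1 | $10h<\varrho\le5g$ | $-\varrho$ |
| 2 | $\varrho>5g$ and $\lvert b_j(z)-b_j(x)\rvert\le2\eta$ | $\sum_w\exp\big(mW(b_j(wz)-b_j(x))\big)$ |
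| 3, for $j\ge2$, $l\in[L]$ | $\varrho\le10h$ and $\lvert y^{l-1}\rvert\ge\eta>\lvert y^l\rvert$ | $W(y^l)$ |
| 4, for $j\ge2$ | $\varrho\le10h$ and $\lvert y^L\rvert\ge\eta$ | $-\varrho$ |

Each rule orients almost every edge outwards, and continues to do so when $z$ is moved.

**Proposition 2.** *With high probability, $(1-\theta)D_j\le|E_j(x)|\le(1+\theta)D_j$ for all $x$ and $j$, and the following holds. Suppose that a rule of level $j$ applies to $(x_0,z)$, where $x_0$ is $x$ or is joined to $x$ by an edge of level $j$. Then all but at most $\theta D_j$ edges of $E_j(x)$ point away from every $z'$ with $d_j(z,z')\le2h$.*

Fix an outcome for which both propositions hold. Combining the rules gives the only property of $\Gamma$ needed later, besides its size and degrees.

**Theorem 3.** *Let $\chi_x(z):=(1-\varrho_J(x,z)/h)_+$. There are functions $\xi_e:V\to[-1,1]$, indexed by oriented edges and satisfying $\xi_{\bar e}=-\xi_e$, such that for all $x,z\in V$,*
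$$\sum_{j=1}^J\frac1{D_j}\sum_{e\in E_j(x)}\xi_e(z)=\chi_x(z)+\tilde O(\theta).\tag{5}$$
*If $e$ has level $j\ge2$, then $\xi_e(z)$ depends only on $\pi_{j-1}z$, and $|\xi_e(z)-\xi_e(z')|=\tilde O(1/h)$ for adjacent $z,z'$.*

## 4 Related works

Johnson, Lindenstrauss and Schechtman (1986) proved that $e(X)=O(\dim X)$. Lee and Naor (2005) used random partitions to prove $e(\ell_2^n)=O(\sqrt n)$, and Naor (2024) proved that $e(\ell_\infty^n)$ has order $\sqrt n$.

The bound $e(\ell_1^n)\ge c\sqrt n$ follows from the badly complemented subspaces of Sobczyk (1941) and the linearization of Lindenstrauss (1964); see Brudnyi and Brudnyi (2007). By the theorem of Kadec and Snobar (1971), this method cannot exceed $\sqrt n$. Naor (2021) describes the largest value of $e(X)$ in dimension $n$ as a major open question, with bounds of orders $\sqrt n$ and $n$. For Euclidean space, Mendel and Naor (2013) proved $e(\ell_2^n)\ge cn^{1/4}$.

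Let $e_R(X,Z)$ be the extension modulus for a fixed target $Z$ and subsets of at most $R$ points. Johnson and Lindenstrauss (1984) obtained lower bounds by discretizing linear examples. For $X=\ell_p$ with $p\in[1,2]$, this approach is limited to $(\log R)^{1/p-1/2}$. Naor and Rabani (2017, Section 1.3) ask whether, for every such $p$, some $Z$ satisfies
$$\lim_{R\to\infty}\frac{e_R(\ell_p,Z)}{(\log R)^{1/p-1/2}}=\infty,\tag{6}$$
and note that this holds for $p>4/3$. They also prove a lower bound of order $\sqrt{\log R}$ for general metric spaces, using expanders and Wasserstein targets. We use the same kind of target.

Section 5 draws on three ideas from the linear theory: trace duality, the random quotients of $\ell_1^M$ introduced by Gluskin (1981), and the truncation of frame coefficients used for Kashin representations by Lyubarskii and Vershynin (2010).

## 5 A Euclidean set in a quotient of $\ell_1^M$

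### 5.1 The set and the target space

For each $j\in[J]$, choose unit vectors $\psi_j(v)$, $v\in\pi_j(V)$, whose pairwise inner products have absolute value at most $1/8$. Random sign vectors achieve this in dimension $O(\log|V|)$. Put
$$\Psi(x):=\big(2^j\psi_j(\pi_jx)\big)_{j\in[J]}\in\mathbb R^d,\qquad d=\tilde O(h^{3/2}).$$
Let $\mathcal G$ be the union of the segments $[\Psi(x),\Psi(x')]$ over the edges $e=(x,x')$ of $\Gamma$, and write $\tau_e:=\Psi(x')-\Psi(x)$.

**Proposition 4.** *The functions $\xi_e$ and $\chi_x$ extend to $\mathcal G$ by linear interpolation, and $\chi_x$ is $3\cdot2^{-J}$-Lipschitz. If $e$ has level $j$, then $\|\tau_e\|_2\le4\cdot2^j$. If also $j\ge2$, then for $y,y'\in\mathcal G$ and $t=2^{-j}\|y-y'\|_2$,*
$$|\xi_e(y)-\xi_e(y')|\le\min\{6t,\ \tilde O(t/h)+36t^2\}.\tag{7}$$

Let $B\in\{h^4,h^{9/2}\}$, $N:=2Bd$ and $M:=\max\{4N,h^6\}$. Regard $\mathcal G^B$ as a subset of $H:=\mathbb R^{Bd}\subset\mathbb R^N$.

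Let $\Omega$ be a maximal $B$-separated subset of $\mathcal G^B$ in the Euclidean metric. Each $y\in\mathcal G^B$ is within distance $B$ of some $y^\circ\in\Omega$. Since $\mathcal G^B$ has diameter $h^{O(1)}$, a volume comparison gives $\log|\Omega|=O(NL)$.

Let $Z$ be the space of signed measures on $\Omega$ of total mass zero, with norm
$$\|\nu\|_Z:=\sup\{\langle\varphi,\nu\rangle:\ \varphi\text{ is 1-Lipschitz on }(\Omega,\|\cdot\|_2)\}.$$
By separation, the total variation norm of $\nu$ is at most $2\|\nu\|_Z/B$. Fix $y_0\in\Omega$. The function to be extended is $f(y):=\delta_y-\delta_{y_0}$, which is 1-Lipschitz for the Euclidean metric.

### 5.2 The norm

Choose oriented edges $e_1,\dots,e_B$ independently, an edge of level $j$ having probability proportional to $1/D_j$. Let $j_i$ be the level of $e_i$, and let $\tau_i\in H$ be $\tau_{e_i}$ placed in the $i$th block.

**Proposition 5.** *There are $u_1,\dots,u_M\in\mathbb R^N$ with $M^{-1}\sum_ku_ku_k^{\mathsf T}=I$ and the following properties.*

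1. *$\|u_k\|_2^2\le2N$, and $|\langle u_k,u_{k'}\rangle|\le C\sqrt{NL}$ for $k\ne k'$.*
2. *The normed space $X$ with unit ball $\operatorname{conv}\{\pm u_k\}$ satisfies $\|y\|_X\le\|y\|_2$ on $\mathbb R^N$, and $\|y\|_2\le C\sqrt L\|y\|_X$ on $H$.*
3. *With probability at least $1-h^{-50}$, the tuple $(e_i)$ is **regular**: the matrix $A_{ki}:=2^{-j_i}\langle u_k,\tau_i\rangle$ has entries bounded by $C\sqrt L$, and every submatrix with at most $2h^4$ rows has operator norm at most $C\sqrt{BL}$.*

For a regular tuple, the flows can be expanded in the vectors $u_k$ with coefficients of small Lipschitz constant.

**Proposition 6.** *For every regular tuple there are functions $\varphi_1,\dots,\varphi_M:\Omega\to\mathbb R$, with Euclidean Lipschitz constants $\tilde O(\sqrt B/h)$, such that*
$$\sum_{i=1}^B\xi_{e_i}(z_i)\,\tau_i=\frac1M\sum_{k=1}^M\varphi_k(z)\,u_k\qquad\text{for all }z=(z_1,\dots,z_B)\in\Omega .$$

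Together with (5), this gives the main inequality.

**Theorem 7.** *Let $F:\mathbb R^N\to Z$ be $C^1$. Suppose that for all $y\in\mathcal G^B$ and $k\in[M]$,*
$$\|DF(y)u_k\|_Z\le K,\qquad\|F(y)-f(y^\circ)\|_Z\le KB.$$
*Then $K=\tilde\Omega(h\sqrt B)$.*

## 6 Lower bounds for Lipschitz extension

The choice $B=h^{9/2}$ gives the result for $\ell_1^n$.

**Theorem 8.** *For all sufficiently large $n$,*
$$e(\ell_1^n)\ge\frac{n^{13/24}}{(\log n)^C}.$$
*This loss occurs for a function from a set of at most $e^n$ points into a finite-dimensional space.*

The choice $B=h^4$ gives a larger exponent for the quotient space.

**Theorem 9.** *For all sufficiently large $n$ there is an $n$-dimensional normed space $X$ with*
$$e(X)\ge\frac{n^{6/11}}{(\log n)^C}.$$

Since the sets in Theorem 8 are finite, the question (6) has a positive answer.

**Corollary 10.** *There is a separable reflexive Banach space $Z_\infty$ such that, for all $p\in[1,2]$ and all sufficiently large $n$ and $R$,*
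$$e(\ell_p^n)\ge\frac{n^{\frac1p-\frac12+\frac1{24}}}{(\log n)^C},\qquad e_R(\ell_p,Z_\infty)\ge\frac{(\log R)^{\frac1p-\frac12+\frac1{24}}}{(\log\log R)^C}.$$

**Comparison of bounds.** The best published lower bounds known to us in the settings of Theorems 8 and 9 both have exponent $1/2$. The new exponents are $0.541\ldots$ and $0.545\ldots$. Corollary 10 also shows that $e(\ell_p^n)$ is polynomially larger than $\sqrt n$ for $1\le p<24/23$. For $p$ near 2, it is weaker than the bound with exponent $1/4$ that follows from Mendel and Naor (2013).

## 7 Conclusion

The linear lower bound for the Lipschitz extension modulus of $\ell_1^n$ is not sharp, and the same is true for finite subsets of $\ell_p$ for every $p\in[1,2]$. A gap remains between $n^{13/24-o(1)}$ and the upper bound $O(n)$. By John's theorem, $e(X)\le\sqrt n\,e(\ell_2^n)$ in dimension $n$. An exponent above $3/4$ for any norm would therefore also improve the Euclidean lower bound $n^{1/4}$.

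## Appendix A. Section 3 Proofs

**Proof (Proposition 1).** There are $e^{O(mL^3)}$ choices of a level, a stage, a state, a short word and an edge. When $t$ is a fixed positive multiple of $L^2$, the probability in (2) is at most $e^{-cmL^4}$. We may therefore assume that all applications of (2) below succeed.

A short word follows distinct edges of $Q_{j-1}$. Hence the coordinates of its change in $b_{j-1}$ are independent and sub-Gaussian with parameter $O(\sqrt{h/g})$. The coordinates of the change in $c_j^l$ in (4) are independent and sub-Gaussian with parameter $O(\epsilon)$. Part 1 follows from (2).

A closed short word traces a walk in a subtree of $Q_j$, so its crossings of an edge $a$ alternate in direction. Each crossing contributes $\pm\kappa M_a^l\tilde\phi(c_j^{l-1})$, evaluated at the state lying over the tail of $a$. Pairing consecutive crossings gives the stated formula, with
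$$v_a=\pm\sum_{\text{pairs}}\Big(\tilde\phi\big(c_j^{l-1}(w'z')\big)-\tilde\phi\big(c_j^{l-1}(z')\big)\Big).\tag{8}$$
Here the $w'$ are disjoint closed subwords of $w$, and $z'$ is the state at the start of $w'$. These vectors have the claimed dependence on the random data.

Conditionally on the $v_a$, the coordinates of $\kappa\sum_aM_a^lv_a$ are independent and sub-Gaussian with parameter $O(\epsilon\sqrt r\max_a|v_a|)$. By (2),
$$\Big|\kappa\sum_aM_a^lv_a\Big|\le L^{-2}\sqrt{r/h}\,\max_a|v_a|.\tag{9}$$
The same argument applies with one term omitted.

For $l=1$, replace $\tilde\phi$ by $\phi$ in (8), at a cost of $O(rh^{-10})$, and write the result as a sum of one-step increments. By Taylor's formula, each coordinate is a martingale with at most $r$ increments of size $O(g^{-1/2})$, plus an error $O(r/g)$. The $m$ pairs of coordinates are independent. Thus (2) gives $|v_a|\le\frac1{10}L^2\sqrt{r/g}\le\beta$, and (9) gives the required bound.

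For $l\ge2$, apply the bound for stage $l-1$ to each subword in (8). This gives
$$|v_a|\le7\cdot2^{-(l-1)}r/\sqrt{hg}\le\beta,$$
where the rounding errors are absorbed because $2^{-l}\ge1/h$. Since $r\le30h$, (9) completes the induction. ∎

**Proof (Proposition 2).** We exclude the event on which Proposition 1 fails. Every further failure probability for a fixed rule and pair of states will be $O(e^{-h^2})$. This suffices because $\log|V|=\tilde O(h^{3/2})$.

For $j\ge2$, conditionally on the action, the $2\Delta$ pairs of level $j$ at $x$ are open independently with probability $p_0$. As $D_j\ge h^{30}$, Chernoff's inequality gives the degree bounds.

Suppose a rule applies to $(x_0,z)$. By Proposition 1.1, its conditions hold at $(x,z)$ up to an error of $1$ in $\varrho$ and $o(1)$ in the norms. Only these relaxed conditions are used below.

The potentials, and the gates of level $j$, depend only on $\pi_{j-1}$. We may thus assume that $z'=w'z$, where $w'$ has length at most $2h$, uses letters of level at least $j-1$, and has all its steps of level $j$ open. For Rules 3 and 4 it follows that $\hat z'=w\hat z$ for a closed reduced word $w$ of length at most $26h$.

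For a letter $s$ of level $j$, let $a$ be the edge of $Q_j$ joining $q_j(x)$ and $sq_j(x)$. For a state $\omega$ with $q_j(\omega)=q_j(x)$, let $\omega^*$ be whichever of $\omega,s\omega$ lies over the tail of $a$.

*Rule 1.* The walk $w'$ does not reach $q_j(x)$. By the girth bound, $\varrho_j(sx,z')=\varrho_j(x,z')+1$, unless $a$ is the first edge of the geodesic from $q_j(x)$ to $q_j(z)$.

*Rule 2.* For a reduced word $w$ of length $r\in[g,5g]$,
$$\mathbb EW(b_j(wz)-b_j(z))=\cos(2\pi/\sqrt g)^r\le e^{-2\pi^2}.$$
There are $e^{O(gL)}=e^{o(m)}$ such paths in $Q_j$. By (1), with high probability all these values of $W$ are at most $0.1$. For these words and $x'\in\{x,sx\}$, the Lipschitz bound for $W$ then gives $W(b_j(wz)-b_j(x'))\le0.3$.

Let $\Phi_0(x')$ be the part of $\Phi(x',z)$ coming from words of length at most $g$. Written in terms of $z$, the sum $\Phi(x',z')$ includes all of these words, and only words of length at most $5g$. Therefore
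$$0\le\Phi(x',z')-\Phi_0(x')\le e^{0.4m}.$$
The empty word gives $\Phi_0(x)\ge e^{0.99m}$. It is thus enough that $\Phi_0(sx)\le\Phi_0(x)/2$.

Condition on the $\zeta$'s of the edges not incident to $q_j(x)$. This fixes every term of $\Phi_0(x)$. The terms with $W<0.9$ contribute at most $e^{(0.9+o(1))m}$ to $\Phi_0(sx)$.

Write any other term as $\exp(\sum_i\cos\alpha_i)$, and put $\vartheta=2\pi/\sqrt g$. Then $\sum_i\cos\alpha_i\ge0.9m$, and so $\sum_i\sin^2\alpha_i\le0.2m$. Passing from $x$ to $sx$ multiplies this term, in expectation, by
$$\prod_ie^{(\cos\vartheta-1)\cos\alpha_i}\cosh(\sin\vartheta\sin\alpha_i)\le e^{-0.3m\vartheta^2}\le e^{-10L^4}.$$
By Markov's inequality each letter fails with probability at most $4e^{-10L^4}$, independently of the others. The probability that $h^2$ letters fail is at most $(8\Delta e^{-10L^4})^{h^2}\le e^{-h^2}$.

*Rule 3.* Fix $l$ and a pair $(x,\hat z)$ with $q_j(\hat z)=q_j(x)$, $|y^{l-1}|\ge0.9\eta$ and $|y^l|\le2\eta$. Condition on the $\zeta$'s and the matrices of stages below $l$, assuming those conclusions of Proposition 1 that involve only them. Write $y=y^l$ and $M_a=M_a^l$.

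For a letter $s$ and a closed word $w$, the change in potential is
$$\mathcal D=W\big(y+\delta+\kappa M_a(v_a+\rho+\rho')\big)-W\big(y+\delta+\kappa M_av_a\big).$$
Here $\delta=\kappa\sum_{a'\ne a}M_{a'}v_{a'}$, we take $v_a=0$ if $w$ does not cross $a$, and
$$\pm\rho=\tilde\phi(c_j^{l-1}(\hat z^*))-\tilde\phi(c_j^{l-1}(x^*)),\qquad\pm\rho'=\tilde\phi(c_j^{l-1}((w\hat z)^*))-\tilde\phi(c_j^{l-1}(\hat z^*)),$$
with the plus sign when $s$ is a positive letter. Proposition 1, applied to $w$ and $sws^{-1}$, gives $\eta\le|\rho|\le3$, $|\rho'|\le7\beta$ and $|v_a|\le\beta$.

Let $\mathbb E_a$ and $\mathbb P_a$ refer to $M_a$ alone, and suppose that $|\delta|\le\beta$. For $|v|\le4$,
$$\mathbb E_aW(y+\delta+\kappa M_av)=W(y+\delta)\prod_k\cos(2\pi\kappa v_k)=W(y+\delta)\big(1-(2\pi^2+o(1))\epsilon^2|v|^2\big).$$
Since $W(y+\delta)\ge1/2$, this gives $\mathbb E_a\mathcal D\le-3\eta^2\epsilon^2$.

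Split $\mathcal D=\mathcal D_1+\mathcal D_2$, where $\mathcal D_1:=W(y+\kappa M_a\rho)-W(y)$ does not depend on $w$. Both parts are averages of $m$ terms, the $i$th depending only on the $i$th row of $M_a$. The terms of $\mathcal D_1$ are sub-Gaussian with parameter $O(\epsilon)$. The $i$th term of $\mathcal D_2$ has absolute value at most
$$C\big(|\kappa(M_av_a)_i|+|\kappa(M_a\rho')_i|+|\delta_i|\,|\kappa(M_a\rho)_i|\big),$$
so it is sub-Gaussian with parameter $O(\epsilon(\beta+|\delta_i|))$. By (1),
$$\mathbb P_a[\mathcal D_1-\mathbb E_a\mathcal D_1\ge\eta^2\epsilon^2]\le2e^{-cm\epsilon^2}\le e^{-\sqrt h},\tag{10}$$
$$\mathbb P_a[\mathcal D_2-\mathbb E_a\mathcal D_2\ge\eta^2\epsilon^2]\le2e^{-cm\epsilon^2/\beta^2}=2e^{-chL^4}.\tag{11}$$
The events in (10) are independent for different letters. The probability that $h^2$ of them occur is at most $(2\Delta e^{-\sqrt h})^{h^2}\le e^{-h^2}$.

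Call $w$ a *witness* for $s$ if $|\delta|\le\beta$ and the event in (11) occurs. Suppose that $h^4$ letters have witnesses, and choose one witness for each. A witness crosses at most $30h$ edges. We can therefore select $h^2\le h^4/(60h+1)$ of the letters so that no selected witness crosses the edge of another selected letter.

For a fixed list of this kind, condition on all matrices except those of the selected edges. The $h^2$ witness events are then independent, and each is bounded by (11). There are $e^{O(hL)h^2}$ lists, so the total probability is at most $e^{-h^2}$.

Finally, $|\delta|\le\beta$ always holds under Proposition 1. Hence all but $h^2+h^4\le\theta D_j$ letters have $\mathcal D<0$ for every $w$.

*Rule 4.* Condition on the action. We have $|c_j^L(\hat z^*)-c_j^L(x^*)|\ge0.8\eta$. So at least $\eta^2m$ coordinates of this difference have size at least $\eta/2$. Call these coordinates *large*.

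The probability that $\{x,sx\}$ is open and its gate selects no large coordinate is at most $p_0(1-\eta^2)^T\le p_0h^{-20}$. These events are independent for different $s$. By Chernoff's inequality, at most $\theta D_j/2$ of them occur, except with probability $e^{-h^2}$.

Consider any other open edge $(x,sx)$, and suppose that the walk $w'$ crosses $a$. Let $z''$ be the state over the tail of $a$ at this crossing. It is obtained from $\hat z^*$ by a closed short word. By Proposition 1.2, every coordinate of $c_j^L(z'')-c_j^L(\hat z^*)$ has size at most $\sqrt m\cdot30/\sqrt{hg}=o(1)$.

Both $z''$ and $x^*$ pass the gate of $a$, whose arcs have length $\eta/10$. This is impossible at a large coordinate. Thus $w'$ does not cross $a$, and we conclude as for Rule 1. ∎

**Proof (Theorem 3).** For a rule $\mathsf r$ of level $j$, let $U_x$ be the set of $z$ such that $\mathsf r$ applies to $(x,z)$. Let $O_e$ be the set of $z$ from which $e$ points away, so that $O_e\cap O_{\bar e}=\emptyset$. Define
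$$\sigma_x^{\mathsf r}(z):=\big(1-d_j(z,U_x)/h\big)_+,\qquad o_e^{\mathsf r}(z):=\min\{1,\ d_j(z,V\setminus O_e)/h\}.$$
These functions depend only on $\pi_{j-1}z$, and change by at most $1/h$ along an edge.

Add a Rule 0 of level 1, with condition $\varrho_1\le10h$ and potential $-\varrho_1$. For this rule, let $\sigma_x$ and $o_e$ be the indicators of $U_x$ and $O_e$.

Some rule applies whenever $\chi_x(z)>0$. If $\varrho_j\le10h$ for every $j$, then Rule 0 applies. Otherwise take the largest $j$ with $\varrho_j>10h$, and note that $j<J$. If neither Rule 1 nor Rule 2 of level $j$ applies, then $|b_j(z)-b_j(x)|>2\eta$. At level $j+1$, Proposition 1.1 then gives $|y^0|\ge\eta$. Rule 3 applies for the first $l$ with $|y^l|<\eta$, and Rule 4 applies if there is no such $l$.

Order the $O(L^2)$ rules by nonincreasing level. For an edge $e=(x,x')$ of level $j$, set
$$\lambda_x^{\mathsf r}:=\chi_x\,\sigma_x^{\mathsf r}\prod_{\mathsf r'\text{ before }\mathsf r}(1-\sigma_x^{\mathsf r'}),\qquad\xi_e:=\sum_{\mathsf r\text{ of level }j}\big(\lambda_x^{\mathsf r}o_e^{\mathsf r}-\lambda_{x'}^{\mathsf r}o_{\bar e}^{\mathsf r}\big).$$
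The previous paragraph shows that $\sum_{\mathsf r}\lambda_x^{\mathsf r}=\chi_x$. Hence $|\xi_e|\le1$, and antisymmetry is immediate. Only $\chi$ and rules of level at least $j$ enter $\xi_e$, which proves the last assertion of the theorem.

It remains to prove (5). Fix $x$, $z$ and a rule $\mathsf r$ of level $j$. Suppose first that $\sigma^{\mathsf r}_{x_0}(z)=0$ for $x_0=x$ and for all its neighbours of level $j$. Then the rule contributes $0=\lambda_x^{\mathsf r}(z)$ to (5).

Otherwise, $o_e^{\mathsf r}(z)=1$ and $o_{\bar e}^{\mathsf r}(z)=0$ for all but $\theta D_j$ edges $e\in E_j(x)$. This follows from Proposition 2, or from the girth bound for Rule 0. The contribution is then $\lambda_x^{\mathsf r}(z)+O(\theta)$. Summing over the rules proves (5). ∎

## Appendix B. Section 5 Proofs

**Proof (Proposition 4).** If a real vector $(\nu_v)$ has at most four nonzero entries, the bound on inner products gives
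$$\|\nu\|_1\le3\Big\|\sum_v\nu_v\psi_j(v)\Big\|_2.\tag{12}$$
Taking $j=1$ shows that each $y\in\mathcal G$ is the $\Psi$-barycentre of a unique probability vector $\omega_y$ supported on an edge. So the interpolations are well defined. Taking $j=J$ gives the bound for $\chi_x$. An edge of level $j$ changes only the first $j$ components of $\Psi$, which bounds $\tau_e$.

Let $\Theta$ be the $\ell_1$ distance between the images of $\omega_y$ and $\omega_{y'}$ under $\pi_{j-1}$. By (12), $|\xi_e(y)-\xi_e(y')|\le\Theta\le6t$. If the two images have disjoint supports, then $\Theta=2$, and so $\Theta\le\Theta^2\le36t^2$. Otherwise $\xi_e$ varies by $\tilde O(1/h)$ on the union of the supports, and the difference is $\tilde O(\Theta/h)$. ∎

**Proof (Proposition 5).** Let $Y$ be a uniformly random $M\times N$ matrix with orthonormal columns. Let $u_k$ be $\sqrt M$ times its $k$th row. Then $M^{-1}\sum_ku_ku_k^{\mathsf T}=I$, and hence
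$$\|y\|_X\le M^{-1}\sum_k|\langle u_k,y\rangle|\le\|y\|_2.$$

For a fixed unit vector $v\in\mathbb R^M$, concentration on the sphere gives $M\|Y^{\mathsf T}v\|_2^2=N+O(\sqrt{NL})$ with probability at least $1-M^{-3}$. Applying this to the coordinate vectors, and to their normalized pairwise sums and differences, proves Part 1 with high probability.

Part 1 implies $\mathbb E\max_k|\langle\gamma,u_k\rangle|=O(\sqrt{NL})$. Both Part 1 and the law of $Y$ are invariant under rotations of $\mathbb R^N$. Thus (3) and Markov's inequality show that Parts 1 and 2 hold with probability at least $1/2$.

Fix a tuple $(e_i)$. The vectors $2^{-j_i}\tau_i$ are orthogonal and have length at most $4$. So for fixed unit vectors $v,v'$, the variable $\langle v,Av'\rangle$ is sub-Gaussian with parameter $O(1)$. This bounds the entries of $A$ by $C\sqrt L$.

For the submatrices, take a union bound over sets of $2h^4$ rows and over $1/4$-nets of the two unit spheres. There are at most $M^{2h^4}9^{2h^4+B}=e^{O(BL)}$ choices. For large $C$, the tuple is therefore regular with probability at least $1-h^{-51}$. Averaging over tuples and applying Markov's inequality gives Part 3 with probability at least $1-1/h$. ∎

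**Proof (Proposition 6).** It suffices to treat each level $j$ separately and add the results. Let $\xi(z):=(\xi_{e_i}(z_i))_{i:\,j_i=j}$ and $f_k(z):=\sum_{i:\,j_i=j}A_{ki}\xi_{e_i}(z_i)$. Then
$$\sum_{i:\,j_i=j}\xi_{e_i}(z_i)\tau_i=\frac{2^j}M\sum_kf_k(z)u_k .$$
If $j=1$, then $|f_k|\le CB\sqrt L$. Since $\Omega$ is $B$-separated, $\operatorname{Lip}(f_k)=\tilde O(1)$, and we take $\varphi_k=2f_k$.

Let $j\ge2$ and $\Lambda:=LB/h^2$. Let $f_k^\flat$ be the truncation of $f_k$ to $[-\Lambda,\Lambda]$, and put $f_k^\sharp:=f_k-f_k^\flat$. Define the $M\times M$ matrix $P:=I-M^{-1}(\langle u_k,u_{k'}\rangle)_{k,k'}$. By Proposition 5 and $M^2\ge Nh^6$,
$$\sum_kP_{kk'}u_k=0,\qquad P_{kk}\ge\tfrac12,\qquad|P_{kk'}|=\tilde O(h^{-3})\quad(k\ne k').$$
The required identity therefore holds with
$$2^{-j}\varphi_k:=f_k-\sum_{k'}\frac{P_{kk'}}{P_{k'k'}}f_{k'}^\sharp=f_k^\flat-\sum_{k'\ne k}\frac{P_{kk'}}{P_{k'k'}}f_{k'}^\sharp .\tag{13}$$

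Fix $z,z'\in\Omega$ and put $t=2^{-j}\|z-z'\|_2$. Applying (7) in each block gives
$$\|\xi(z)-\xi(z')\|_2\le6t,\qquad\|\xi(z)-\xi(z')\|_1\le\tilde O(\sqrt B\,t/h)+36t^2.$$
Since $\min\{\Lambda,t^2\}\le\sqrt\Lambda\,t$, it follows that
$$|f_k^\flat(z)-f_k^\flat(z')|\le\min\big\{2\Lambda,\ \tilde O(\sqrt B\,t/h+t^2)\big\}=\tilde O(\sqrt B\,t/h).$$

For each $z$, fewer than $h^4$ of the numbers $f_k^\sharp(z)$ are nonzero. Otherwise regularity would give $L^2B^2=h^4\Lambda^2\le C^2BL\|\xi(z)\|_2^2\le C^2LB^2$, which is false for large $h$.

So $f^\sharp(z)-f^\sharp(z')$ is supported on at most $2h^4$ indices, and each entry is at most $|f_k(z)-f_k(z')|$ in absolute value. By the Cauchy–Schwarz inequality and regularity,
$$\|f^\sharp(z)-f^\sharp(z')\|_1\le\sqrt{2h^4}\cdot C\sqrt{BL}\cdot6t .$$
Multiplying by $\tilde O(h^{-3})$ shows that the last sum in (13) also changes by $\tilde O(\sqrt B\,t/h)$. Hence $\operatorname{Lip}(\varphi_k)=\tilde O(\sqrt B/h)$. ∎

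**Proof (Theorem 7).** We may assume that $1\le K\le h^4$. For $y\in\mathcal G^B$, put $\mu(y):=F(y)+\delta_{y_0}$. Then $\|\mu(y)-\delta_{y^\circ}\|_Z\le KB$, so $\mu(y)$ has total variation norm at most $3K$.

Fix $i$ and fix all blocks of $y$ except the $i$th. Write $\mu_x$ for $\mu(y)$ when $y_i=\Psi(x)$. Regard $\xi_e$ and $\chi_x$ as functions of the $i$th block of a point of $\Omega$. Since $\chi_x(x)=1$, Proposition 4 gives
$$\langle\chi_x,\mu_x\rangle=1+O(2^{-J}KB)=1+o(1).$$
By antisymmetry and (5),
$$\frac1{|V|}\sum_{x}\sum_j\frac1{D_j}\sum_{e=(x,x')\in E_j(x)}\langle\xi_e,\mu_x-\mu_{x'}\rangle=\frac2{|V|}\sum_x\big(\langle\chi_x,\mu_x\rangle+\tilde O(\theta K)\big)=2+o(1).\tag{14}$$
The weights on the left-hand side add up to $(1+O(\theta))J$.

Now sample the tuple $(e_i)$, and let each $y_i$ be an independent uniform point of the segment of $e_i$. Writing $\mu_x-\mu_{x'}$ in (14) as an integral of $-DF(y)\tau_i$, and summing over $i$, gives
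$$\frac BJ\le-\,\mathbb E\sum_{i=1}^B\big\langle\xi_{e_i},DF(y)\tau_i\big\rangle.\tag{15}$$

The sum inside the expectation always has absolute value at most $B\cdot(2/B)\cdot4K2^J\le8h^{14}$. So irregular tuples contribute $o(1)$.

For a regular tuple, apply the identity of Proposition 6 at each $z\in\Omega$. By linearity, the sum equals $M^{-1}\sum_k\langle\varphi_k,DF(y)u_k\rangle$, whose absolute value is $\tilde O(K\sqrt B/h)$. Substituting in (15) gives $K=\tilde\Omega(h\sqrt B)$. ∎

## Appendix C. Section 6 Proofs

**Proof (Theorem 8).** Take $B=h^{9/2}$, so that $M=\tilde O(h^6)$. Let $G:\ell_1^M\to X$ send the $k$th coordinate vector $\mathbf e_k$ to $u_k$. Put $\iota y:=(\langle u_k,y\rangle/M)_{k\in[M]}$. Then $\|G\|\le1$, $G\iota=I$ and $\|\iota y\|_1\le\|y\|_2$. Moreover $\iota u_k=\mathbf e_k-P\mathbf e_k$, where $P$ is the orthogonal projection onto $\ker G$.

Let $\mathcal Q\subset\ker G$ be a centred cube of side $\alpha=h^{10}$ with respect to an orthonormal basis. Let $\mathcal N\subset\mathcal Q$ be a 1-net for the $\ell_1$ norm with $\log|\mathcal N|=O(ML)$. The set $\tilde\Omega:=\iota\Omega+\mathcal N$ satisfies $\log|\tilde\Omega|=\tilde O(h^6)$. By Proposition 5.2, $f\circ G$ is $O(\sqrt L)$-Lipschitz on $\tilde\Omega$.

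Suppose that $f\circ G$ has a $K$-Lipschitz extension to $\ell_1^M$. Smoothing it over a cube of side $1/M$ gives a $K$-Lipschitz $C^1$ map $\tilde F$, which is within $K$ of $f\circ G$ on $\tilde\Omega$. For $y\in\mathcal G^B$ and $v\in\mathcal Q$,
$$\|\tilde F(\iota y+v)-f(y^\circ)\|_Z\le K(B+2).\tag{16}$$

Define $F(y):=\mathbb E\tilde F(\iota y+v)$, with $v$ uniform on $\mathcal Q$. By (16) and the formula for the derivative of a cube average, the average of $D\tilde F(\iota y+v)$ along each axis of $\mathcal Q$ has norm at most $2K(B+2)/\alpha$. Therefore
$$\|DF(y)u_k\|_Z\le K+\sqrt M\cdot2K(B+2)/\alpha\le2K.$$
Theorem 7 applies with $2K$ in place of $K$, and gives $K=\tilde\Omega(h^{13/4})$.

Given $n$, take the largest $h$ for which $M$ and $\log|\tilde\Omega|$ are at most $n$. Then $h\ge n^{1/6}/(\log n)^{O(1)}$. Since $\ell_1^M\subseteq\ell_1^n$, the result follows. ∎

**Proof (Theorem 9).** Take $B=h^4$, so that $N=\tilde O(h^{11/2})$. By Proposition 5.2, $f$ is $O(\sqrt L)$-Lipschitz on $\Omega\subset X$. Smooth any $K$-Lipschitz extension over a cube of side $1/N$. The resulting map satisfies the hypotheses of Theorem 7 with $2K$ in place of $K$. Hence $K=\tilde\Omega(h^3)$.

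Given $n$, take the largest $h$ with $N\le n$, and embed $X$ isometrically in an $n$-dimensional space. ∎

**Proof (Corollary 10).** On $\mathbb R^n$ we have $\|x\|_p\le\|x\|_1\le n^{1-1/p}\|x\|_p$. So the example of Theorem 8, viewed in $\ell_p^n$, forces a loss of at least $n^{1/p-11/24}/(\log n)^C$.

Let $Z_\infty$ be the $\ell_2$-sum of the finite-dimensional target spaces of these examples. Each summand is the range of a projection of norm one, so the lower bounds persist for the target $Z_\infty$. Taking $n=\lfloor\log R\rfloor$ gives the second inequality. ∎
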